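\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\e}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Type II singularities of the Yamabe flow]{Classification of type II singularities of the conformally flat Yamabe flow with a slow cylindrical tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complete conformally flat Yamabe flows on $\R^n$ whose initial metric approaches a cylinder from below at a subexponential rate. Assuming only an expansion at infinity, we find the blow-up rate of the scalar curvature and show that the solution behaves in exactly one of three ways. In the first, the singularity is modeled on the steady soliton. In the other two it is modeled on the Riemannian Schwarzschild metric, and we find the much larger blow-up rate of the full curvature. It follows that the theorem of Choi, Daskalopoulos and King holds without positive Ricci curvature, for every singular time, and with an optimal error term. Logarithmic and exponential type II rates occur as well as powers.
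\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and preliminaries}

Let $n\ge3$ and $m=(n-2)/(n+2)$. A family of conformally flat metrics $g=u^{1-m}\delta_{ij}$ on $\R^n$ solves Hamilton's \emph{Yamabe flow} $\partial_tg=-Rg$ precisely when
\begin{equation}\label{fde}
u_t=\frac{n-1}{m}\,\Delta u^m .
\end{equation}
For closed manifolds, convergence of the normalized flow was proved in increasing generality by Chow \cite{Ch}, Ye \cite{Y}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B1,B2}. Non-compact solutions have a wider range of singularities. A singularity at time $T$ is of \emph{type I} if $(T-t)\sup|\Rm|$ stays bounded, and of \emph{type II} otherwise. As in \cite{CDK}, we normalize the norm so that $|\Rm|=|R|/\sqrt{n(n-1)}$ on space forms.

Suppose that $g_0$ is asymptotic to the cylinder which vanishes at time $T$, that is, $|x|^2u_0^{1-m}\to(n-1)(n-2)T$. The singularity then depends on the next term of the expansion. For data close to a shrinking soliton this term is a power of $|x|$, and convergence to the soliton was studied by Daskalopoulos and Sesum \cite{DS1}, Daskalopoulos, King and Sesum \cite{DKS}, and Hui and Kim \cite{HK}. The first two papers also exhibit solutions that outlive their tail. For the classification of solitons see \cite{DS2} and, without curvature assumptions, \cite{M}. Choi and Daskalopoulos \cite{CD} discovered that slower tails produce type II singularities.

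The most precise result on these singularities that we know of is due to Choi, Daskalopoulos and King \cite[Theorem 1.2]{CDK}. Given $\gamma,A>0$, they assume that $g_0$ has \emph{positive Ricci curvature}, that $T$ is \emph{sufficiently small}, that $|x|^2u_0^{1-m}<(n-1)(n-2)T$ everywhere, and that
\begin{equation}\label{cdk}
u_0^{1-m}=\frac{(n-1)(n-2)}{|x|^2}\Big(T-(s/A)^{-1/\gamma}+O\big(s^{-1/\gamma-1}\big)\Big),\qquad s=\ln|x|\to\infty .
\end{equation}
They conclude that $\limsup_{t\to T}(T-t)^{1+\gamma}\sup|\Rm|=2\gamma A/\sqrt{n(n-1)}$ and that the blow-up limit is a steady soliton.

We keep only the expansion at infinity, in a more general form, and determine all singularities which can then occur.

\begin{definition}
A $C^3$ function $\phi(s)$, defined for large $s$, is an \emph{admissible profile} if $\phi'<0$, $\phi\to0$, and $L:=-\ln|\phi'|$ satisfies
\[
L\to\infty,\qquad L'\to0,\qquad LL''\to0\qquad\text{as }s\to\infty .
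\]
For such a profile and $T>0$ we put
\[
q:=\big(L'^2+1/L\big)^{1/2},\qquad S(t):=\phi^{-1}(T-t),\qquad \rho(t):=S'(t).
\]
\end{definition}

Examples are $1/\ln s$, $s^{-1/\gamma}$, $e^{-s^\alpha}$ with $0<\alpha<1$, and $e^{-s/\ln s}$. One always has $q\to0$ and $(T-t)\rho(t)\to\infty$. Let $g_{\rm sol}$ be the radial steady soliton on $\R^n$ with maximal scalar curvature $2$, normalized in Section \ref{sec-not}. Let
\[
g_{\rm Sch}=\cosh^{\frac4{n-2}}\big(\tfrac{n-2}2s\big)\,(ds^2+g_{S^{n-1}})
\]
be the Riemannian Schwarzschild metric. It is scalar flat, hence a static solution of the flow. We write $f\sim g$ if $f/g\to1$. Our main result is the following.

\begin{thm}\label{main}
Let $T>0$, let $\phi$ be admissible, and let $g_0=u_0^{1-m}\delta_{ij}$ be any smooth metric on $\R^n$ with
\begin{equation}\label{tail}
u_0^{1-m}=\frac{(n-1)(n-2)}{|x|^2}\Big(T-\phi(s)+o\Big(\frac{|\phi'(s)|}{q(s)}\Big)\Big),\qquad s=\ln|x|\to\infty .
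\end{equation}
Then the Yamabe flow starting from $g_0$ has a type II singularity at time $T$, and
\begin{equation}\label{Rrate}
\sup_{\R^n}R(\cdot,t)\sim2\rho(t)\qquad\text{as }t\to T^- .
\end{equation}
There is a function $\xi(t)=S(t)+o(\ln\rho(t))$ such that the pull-back of $\rho(t)g(t)$ by $y\mapsto e^{\xi(t)}y$ converges to $g_{\rm sol}$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$. Moreover, exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item The solution becomes extinct at $T$, the convergence holds in $C^\infty_{\rm loc}(\R^n)$, and
\[
\sup|\Rm|\sim\frac{2\rho(t)}{\sqrt{n(n-1)}} .
\]
\item The solution becomes extinct at $T$, $g(t)/(T-t)$ converges in $C^\infty_{\rm loc}(\R^n)$ to a round metric of scalar curvature $1$, and for some $c>0$
\[
\sup|\Rm|\sim c\,(T-t)^{-1/2}\rho(t)^{1/2}e^{\xi(t)} .
\]
\item The solution is positive at time $T$, and for some $c>0$
\[
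\sup|\Rm|\sim c\,\rho(t)^{1/2}e^{\xi(t)} .
\]
\end{enumerate}
When $g(t)$ is rescaled by $\sup|\Rm|$ and based at points of maximal $|\Rm|$, it converges to a multiple of $g_{\rm sol}$ in case {\rm(a)}, and to a multiple of $g_{\rm Sch}$ in cases {\rm(b)} and {\rm(c)}. Case {\rm(a)} holds whenever
\begin{equation}\label{below}
|x|^2u_0^{1-m}\le(n-1)(n-2)T\qquad\text{on }\R^n .
\end{equation}
\end{thm}

For $\phi=(s/A)^{-1/\gamma}$ we have $\rho=\gamma A(T-t)^{-1-\gamma}$, and $1/q$ is comparable to $\sqrt{\ln s}$. This gives the following improvement of \cite{CDK}.

\begin{cor}\label{power}
Let $\gamma,A,T>0$ be arbitrary. Assume \eqref{below}, and assume \eqref{cdk} with the error term weakened to $o(s^{-1/\gamma-1}\sqrt{\ln s})$. Then
\begin{equation}\label{powerrate}
\lim_{t\to T^-}(T-t)^{1+\gamma}\sup|\Rm|=\frac{2\gamma A}{\sqrt{n(n-1)}},
\end{equation}
and $(T-t)^{-1-\gamma}g(t)$, based at points of maximal curvature, converges to the radial steady soliton of maximal scalar curvature $2\gamma A$.
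\end{cor}

One may also start from the rate $\rho$ and define $\phi$ by $\phi(\int_0^t\rho)=T-t$. Then $L=\ln\rho$, $L'=-(1/\rho)'$ and $L''=-\rho^{-1}(1/\rho)''$, which gives the next statement.

\begin{cor}
Let $0<\rho\in C^2([0,T))$ satisfy $\rho\to\infty$, $(1/\rho)'\to0$ and $\rho^{-1}(\ln\rho)(1/\rho)''\to0$ as $t\to T$. Then some complete Yamabe flow on $\R^n$ has $\sup|\Rm|\sim2\rho/\sqrt{n(n-1)}$, with the steady soliton as its blow-up limit.
\end{cor}

This covers, near $T$, the rates $|\ln(T-t)|^\alpha/(T-t)$ for every $\alpha>0$, $\ln|\ln(T-t)|/(T-t)$ and $e^{1/(T-t)}$. Our second theorem shows that the error term in Corollary \ref{power} is optimal, that all three cases occur, and that (b) is a sharp threshold.

\begin{thm}\label{sharp}
{\rm(i)} For all $\gamma,A,T>0$ there are radial data satisfying \eqref{below}, and \eqref{cdk} with error $O(s^{-1/\gamma-1}\sqrt{\ln s})$, for which \eqref{powerrate} fails.

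{\rm(ii)} Let $u_0$ be in case {\rm(a)} of Theorem \ref{main} and let $0\le\psi\in C_c^\infty(\R^n)$, $\psi\not\equiv0$. There is $\lambda^*\in(0,\infty)$ such that $u_0+\lambda\psi$ is in case {\rm(a)} for $0\le\lambda<\lambda^*$, in case {\rm(b)} for $\lambda=\lambda^*$, and in case {\rm(c)} for $\lambda>\lambda^*$.
\end{thm}

The division into an outer and an inner region comes from \cite{CDK}, and the analogy with the accelerating fronts of Hamel and Roques \cite{HR} was observed in \cite{CD}. The proof in \cite{CDK} uses matched barriers and Chow's Harnack inequality. We use instead the linear heat equation and a weighted $L^1$ comparison, localized with the cut-off device of Herrero and Pierre \cite{HP}. The curvature assumption is replaced by a gradient estimate, which adapts the reflection argument of Ye \cite{Y} (see also \cite{dPS,X}) to a cylindrical end. The use of reflections to prove convergence, as in Section \ref{sec-thr}, is familiar from semilinear equations \cite{HePo}. Thin necks between spheres occur in the ancient solutions of \cite{DdPS}, but we are not aware of an earlier appearance of $g_{\rm Sch}$ as a finite time singularity model of this flow.

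The paper is organized as follows. Section \ref{sec-formal} explains the result formally, and Section \ref{sec-not} contains the notation and a priori estimates. Sections \ref{sec-outer} and \ref{sec-inner} treat the outer and inner regions. In Section \ref{sec-super} we construct supersolutions and obtain case (a). Section \ref{sec-thr} deals with the threshold case and Section \ref{sec-neck} with the neck. The proofs of the theorems are completed in Section \ref{sec-proof}.

\section{Formal matched asymptotics}\label{sec-formal}

This section is motivation only. Write $g=(n-1)(n-2)\,h\,(ds^2+g_{S^{n-1}})$ and $a=(n-2)/2$. In the \emph{outer region} diffusion is weak and $h\approx T-t-\phi(s)$. This vanishes at $s=S(t)$, a point moving with speed $\rho$. In the \emph{inner region} around that point the solution is a traveling wave of speed $\rho$, that is, a steady soliton with maximal scalar curvature $2\rho$.

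Before the wave arrives, perturbations of the tail diffuse with coefficient $1/((n-2)h)$, while $h$ decreases at unit speed from about $T$ to about $1/\rho$. The total diffusion time is therefore of order $\ln\rho=L$. For power profiles, displacements of the tail by $o(\sqrt L)$ are smoothed out, while displacements of order $\sqrt L$ change the speed of the wave.

Behind the wave the metric is almost scalar flat, so $h^{a/2}\approx be^{-as}+\beta e^{as}$. The second term is the tip of the soliton. The first is present when a compact piece of the manifold has not yet collapsed. In that case the sum describes a Schwarzschild neck near $s=S/2$.

\section{Notation and a priori estimates}\label{sec-not}

\subsection{Coordinates}
Put $a=\frac{n-2}2$, $p=\frac1m$, $k=\frac{n+2}4$, and $x=e^s\theta$ with $\theta\in S^{n-1}$. We write
\[
g=(n-1)(n-2)\,h\,(ds^2+g_{S^{n-1}}),\qquad v=h^{a/2},\qquad U=|x|^{-a}v .
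\]
Thus $v^{p-1}=h$, $v^p=h^k$, and $U$ is a constant multiple of $u^m$. Derivatives of $U$ are Euclidean. Other derivatives and integrals are taken on the cylinder $\R\times S^{n-1}$ unless stated otherwise. With $\cL=a^{-2}\Delta-1$, the flow takes the equivalent forms
\begin{gather}
(v^p)_t=k\cL v,\qquad (U^p)_t=ka^{-2}\Delta U,\label{eqv}\\
-Rh=h_t=\frac{\cL v}{v}=\frac1{n-2}\Big(\frac{\Delta h}h+\frac{n-6}4\frac{|\nabla h|^2}{h^2}\Big)-1 .\label{eqh}
\end{gather}
They are invariant under M\"obius transformations and under $h\mapsto\lambda h(\cdot,t/\lambda)$. We write $f\asymp g$ if $f/g$ lies between positive constants. How close ``$t$ near $T$'' must be may depend on all parameters chosen before.

\subsection{The steady soliton}
By \cite{DS2} and \cite[Section 2]{CD}, \eqref{eqh} has a solution $H(s-t)$ such that $H$ defines a smooth metric $g_{\rm sol}$ on $\R^n$, $H'>0$, and
\[
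H(s)=s+o(1)\ \text{ as }s\to\infty,\qquad H(s)\sim H_0e^{2s}\ \text{ as }s\to-\infty .
\]
Its scalar curvature is $H'/H$, which equals $2$ at the origin.

Both $R$ and $|\Rm|$ attain their maximum only at the origin. Indeed, with $y=H'/2H$ the sectional curvatures are a fixed multiple of $k_1=-y'/H$ and $k_2=(1-y^2)/H$. These are equal and positive at the origin, and
\[
2y=\tfrac2{n-2}k_1+k_2,\quad k_2'=2y(k_1-k_2),\quad \big(H^{n/2}(k_1-k_2)\big)'=-(n-2)H^{n/2+1}k_1 .
\]
At a first zero of $k_1$ we would get $k_1'=2(n-2)y^2>0$, which is impossible. Hence $0<k_1<k_2$ and $k_2'<0$.

\subsection{The profile}
Let $\e=-\phi'=e^{-L}$ and $\tau=-\ln(T-t)$. From $|q'|\le|L''|+L^{-2}$, $\rho=e^{L(S)}$ and $(1/\rho)'=-L'(S)$ we get
\begin{equation}\label{prof}
q'=o(1/L),\quad \big(\ln(\e/q)\big)'\to0,\quad (1/\rho)'\to0,\quad (T-t)\rho\to\infty,\quad \tau\le\ln\rho=o(S),
\end{equation}
as $s\to\infty$ or $t\to T$ respectively.

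\subsection{The solution}
We use the following known facts \cite{HP,DK}. Equation \eqref{fde} has a unique nonnegative solution with datum $u_0$. Solutions obey the comparison principle, the $L^1$ contraction principle and the Aronson--B\'enilan inequality $R\ge-1/t$. Our solution is bounded and continuous, and it is smooth and positive until its extinction time. By \cite[Section 4]{DKS}, this time is at least $T$, and $h(s,\theta,t)\to T-t$ as $s\to\infty$ for each $t<T$. Comparison with a shrinking cylinder gives
\begin{equation}\label{cyl}
h\le\sup h(\cdot,0)-t\qquad\text{for }t<T.
\end{equation}

\begin{lemma}\label{restart}
For every small $t_0>0$, the function $E=h(\cdot,t_0)-(T-t_0-\phi)$ satisfies $|E|+|\nabla E|+|\nabla^2E|=o(\e/q)$ as $s\to\infty$.
\end{lemma}

\begin{proof}
The datum lies above that of a Barenblatt solution with small extinction time, namely $h=c|x|^2/(1+|x|^2)$. Hence $h\asymp1$ on $\{s\ge s_1\}\times[0,t_0]$, where $s_1$ is large. There $D=v-(T-t-\phi)^{a/2}$ is a bounded solution of
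\[
D_t=\mathsf a\Delta D+\mathsf cD+O(\e),
\]
with $\mathsf a\asymp1$ and $\mathsf c$ bounded. Let $\delta>0$. By \eqref{tail} and \eqref{prof}, for large $y$ the function $\delta\,(\e/q)(y)\cosh(s-y)$ dominates $|D(\cdot,0)|+\e$ on $s\ge s_1$, and it dominates $|D|$ on $s=s_1$. The maximum principle gives $|D|\le C\delta\,(\e/q)(y)\cosh(s-y)$ for $t\le t_0$. For $t\ge t_0/2$ the coefficients are uniformly H\"older continuous and the source is $O(\e)$ in H\"older norm. Schauder estimates near $s=y$ finish the proof.
\end{proof}

\begin{prop}\label{harnack}
Suppose that $|\nabla\ln h(\cdot,t_0)|$ is bounded. There are $c,C>0$ such that for $t_0\le t<T$
\begin{equation}\label{grad}
|\nabla\ln U|\le\frac C{1+|x|}\ \text{ on }\R^n,\qquad v\ge c\,U(0,t)e^{-as}\ \text{ for }s\ge0 .
\end{equation}
For each $t_0'>t_0$ there are constants such that, for $t_0'\le t<T$ and $j\ge1$,
\begin{equation}\label{der}
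|\nabla^j\ln h|\le C_j,\qquad |h_t|\le C,\qquad |\Rm|\le C/h .
\end{equation}
\end{prop}

\begin{proof}
For $x_0\in\R^n$ put $d_0=1+|x_0|$ and $w(r,\theta,t)=r^aU(x_0+r\theta,t)$. At time $t_0$ we have $U\asymp(1+|x|)^{-a}$ and $|\nabla\ln U|\le C/(1+|x|)$. So at that time $w$ increases in $r$ for $r\le c_1d_0$, $w\ge c_2$ for $r\ge c_1d_0$, and $w\le c_2$ for $r\le c_3d_0$. The constants $c_2$ and $c_3<c_1<1$ do not depend on $x_0$. Therefore
\begin{equation}\label{spheres}
w(r,\theta,t)\le w(\lambda^2/r,\theta,t)\qquad\text{for }0<r\le\lambda\le c_3d_0
\end{equation}
at $t=t_0$. Both sides solve the first equation in \eqref{eqv} in the variables $(\ln r,\theta)$, and they agree at $r=\lambda$. As $r\to0$ the left side tends to $0$, while the right side stays bounded below because the end is cylindrical. This is uniform for $t$ in compact subsets of $[t_0,T)$, by $R\ge-1/t$ and, for small $t$, by the Barenblatt lower bound. The comparison principle gives \eqref{spheres} for all $t\in[t_0,T)$.

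Differentiating at $r=\lambda$ gives $\theta\cdot\nabla\ln U(x_0+\lambda\theta)\ge-a/\lambda$. Given $x$ and $\theta$, we choose $\lambda=c_3(1+|x|)/2$ and $x_0=x-\lambda\theta$, and obtain the first bound in \eqref{grad}. The second follows from the first and from \eqref{spheres} with $x_0=0$.

Next let $\chi$ be a unit size bump function centered at a point $P$ of the cylinder, and let $y(t)=(\int v^p\chi)^{1/k}$. By \eqref{grad} we have $y\asymp h(P,t)$, and then $|y'|\le C$ by \eqref{eqv}. Hence $h\asymp h(P,t)$ on $B_1(P)\times[t-c\,h(P,t),t]$. Interior estimates for the solution rescaled by $1/h(P,t)$ give \eqref{der}.
\end{proof}

We now move the origin of time to a small $t_0>0$ and rename $T-t_0$ as $T$. This does not change $S$ and $\rho$ as functions of $T-t$. Thus in Sections \ref{sec-outer}--\ref{sec-neck} the bounds \eqref{grad}, \eqref{der} and $R\ge-C_0$ hold on $[0,T)$, and
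\begin{equation}\label{data}
h(\cdot,0)=T-\phi+E,\qquad |E|+|\nabla E|+|\nabla^2E|=o(\e/q).
\end{equation}

\section{The outer region}\label{sec-outer}

The position of the soliton will be read off from the linear heat flow $F(\cdot,\sigma)=e^{\sigma\Delta}h(\cdot,0)$. For $t_*$ near $T$, and a number $\xi(t_*)$ to be chosen, put $\Lambda=t_*\rho(t_*)$ and
\begin{equation}\label{defz}
z(s,\theta,t)=\rho(t_*)\Big(F\Big(\xi(t_*)+s,\theta,\frac1{n-2}\ln\frac{\Lambda}{|t|}\Big)-t_*\Big).
\end{equation}
This function solves
\begin{equation}\label{eqz}
(n-2)|t|\,z_t=\Delta z\qquad\text{in }\ \cK_\Lambda:=\{-\Lambda\le t\le-1,\ |s|\le5\ln|t|\}.
\end{equation}

\begin{prop}\label{outer}
There is a $C^1$ function $\xi$ with $\xi=S+o(\ln\rho)$ and $\xi'\sim\rho$ such that
\begin{equation}\label{zbound}
|z|+|\nabla z|+|\Delta z|\le C|t|^{1/4}\qquad\text{in }\cK_\Lambda,
\end{equation}
and $z\to s$ uniformly on bounded sets as $t_*\to T$.
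\end{prop}

\begin{proof}
We evaluate $S$ and $\rho$ at $t_*$, and put $L_*=\ln\rho$ and $\sigma_*=\frac1{n-2}\ln\Lambda$. The letter $\delta$ denotes positive quantities that tend to $0$ as $t_*\to T$. We work in
\[
\Omega=\{|s-S|\le7L_*,\ 0\le\sigma\le2L_*\}.
\]

\emph{Step 1. Localization.} On $I=\{|s-S|\le20L_*\}$ we have $L\sim L_*$ and
\begin{equation}\label{loc}
|L'|\le\delta,\quad |L''|+|q'|\le\frac\delta{L_*},\quad q\ge\frac1{2\sqrt{L_*}},\quad |\nabla^jE|\le\delta\frac\e q\quad(j\le2).
\end{equation}
We redefine $L$ and $q$ outside $I$, and cut off $E$ within distance $1$ of $\partial I$, so that \eqref{loc} holds on the whole line. We extend $\phi$ by $\phi'=-\e=-e^{-L}$. The datum \eqref{data} changes only at distance at least $12L_*$ from $\Omega$, and by at most $C|s-S|e^{\delta|s-S|}$. By the Gaussian decay of the heat kernel,
\begin{equation}\label{split}
F=T-\Psi+\cE+O(\rho^{-2})\ \text{ in }\Omega,\qquad \Psi:=e^{\sigma\Delta}\phi,\quad\cE:=e^{\sigma\Delta}E,
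\end{equation}
and this may be differentiated twice in space.

\emph{Step 2. Estimates for $\Psi$ and $\cE$.} Let $P=-\Psi_s=e^{\sigma\Delta}\e$. For $(s,\sigma)\in\Omega$ with $\sigma>0$ consider the probability measure
\[
d\nu=P(s,\sigma)^{-1}(4\pi\sigma)^{-1/2}\exp\Big(-\frac{(s-y)^2}{4\sigma}-L(y)\Big)dy .
\]
The function $(s-y)^2/4\sigma+L(y)$ has second derivative between $1/(4\sigma)$ and $1/\sigma$. Its minimum point $y_0$ satisfies $s-y_0=2\sigma L'(y_0)$, so $y_0\in I$ and $|L'(y_0)|\le q(y_0)$. Together with \eqref{loc} this gives
\begin{equation}\label{mom}
\int|y-y_0|^2d\nu\le C\sigma,\qquad q(y_0)\sim q(s),\qquad\frac{q(y_0)}{q(y)}\le1+\frac{|y-y_0|}{\sqrt{L_*}} .
\end{equation}
We have $(\ln P)_s=-\int L'd\nu$ and $(\ln P)_{ss}=-\int L''d\nu+\operatorname{Var}_\nu(L')$. Hence
\begin{equation}\label{Pest}
|(\ln P)_s|\le\min\{\delta,Cq(s)\},\qquad|(\ln P)_{ss}|\le\delta/L_*,\qquad|(\ln P)_\sigma|\le\delta .
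\end{equation}
The heat semigroup commutes with $\partial_s$, $\Delta$ and rotations. So \eqref{loc} and \eqref{mom} yield
\begin{equation}\label{E1}
|\cE|+|\nabla\cE|+|\Delta\cE|\le\delta P\int q^{-1}d\nu\le\delta P/q(s).
\end{equation}
For $\sigma\ge L_*/2n$ we claim the better bound
\begin{equation}\label{E2}
|\nabla\cE|+|\Delta\cE|\le\delta P .
\end{equation}
Angular derivatives gain a factor $Ce^{-\sigma}$ over \eqref{E1}, by the spectral gap of $S^{n-1}$. For $\cE_s$ and $\cE_{ss}$ we put one derivative on the kernel. By \eqref{mom} they are then at most
\[
\delta P\int\frac{|s-y|}{2\sigma q(y)}\,d\nu\le\delta P\,\frac{|L'(y_0)|+\sigma^{-1/2}}{q(y_0)}\le\delta P .
\]

\emph{Step 3. Choice of $\xi$.} Let $\bar s(\sigma)$ solve $\bar s'=-(\ln P)_s$ with $\bar s(0)=S$. Along this curve $\Psi$ is constant, equal to $T-t_*$, and $\frac d{d\sigma}\ln P=(\ln P)_{ss}$. By \eqref{Pest}, the point $s_*=\bar s(\sigma_*)$ satisfies
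\[
|s_*-S|\le\delta L_*,\qquad \rho P(s_*,\sigma_*)\to1 .
\]
Also $P\ge\rho^{-1-\delta}$ in $\Omega$, so the error in \eqref{split} is at most $\delta P$.

Fix $\theta_0\in S^{n-1}$. At $\sigma=\sigma_*$ we have $F_s\sim P$ by \eqref{E2}, and $|F(s_*,\theta_0,\sigma_*)-t_*|\le\delta/(\rho q(s_*))$ by \eqref{E1}. On $|s-s_*|\le1/q(s_*)$ we have $q\sim q(s_*)$ and $P\asymp1/\rho$. Hence the equation
\[
F(\xi,\theta_0,\sigma_*)=t_*
\]
has a unique root with $|\xi-S|\le L_*$, and $|\xi-s_*|\le\delta/q(s_*)$. It follows that $|\xi-S|\le\delta L_*$ and, by \eqref{Pest}, that $\rho P(\xi,\sigma_*)\to1$. By the implicit function theorem $\xi$ is $C^1$ and $F_s\xi'+F_\sigma\sigma_*'=1$. Since $F_\sigma=\Delta F=o(1/\rho)$ and $\sigma_*'=o(\rho)$, we get $\xi'\sim\rho$.

\emph{Step 4. Bounds for $z$.} Under \eqref{defz} the set $\cK_\Lambda$ corresponds to a subset of $\Omega$, on which $|\ln(\rho P)|\le\delta(1+\ln|t|)$ by \eqref{Pest}. Where $\sigma\ge L_*/2n$, \eqref{E2} gives
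\[
|\nabla z-\rho P\,\partial_s|+|\Delta z|\le\delta\rho P .
\]
Elsewhere $L_*\le C\ln|t|$, and \eqref{E1} gives $|\nabla z|+|\Delta z|\le C\sqrt{\ln|t|}\,\rho P$. Thus $|\nabla z|+|\Delta z|\le C|t|^{1/8}$ in $\cK_\Lambda$, and $\nabla z\to\partial_s$, $\Delta z\to0$ on bounded sets. Since $z(0,\theta_0,-1)=0$, both assertions follow by integration, using \eqref{eqz}.
\end{proof}

\section{The inner region}\label{sec-inner}

We first show that comparison can be localized without any information on the lateral boundary. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,-1]$, $\chi=0$ on $[0,\infty)$ and $|\chi'|+|\chi''|\le C\chi^m$. A high power of any cut-off has this property. For $\ell\ge2$ put
\[
\omega_\ell(s)=\frac{\chi(|s|-\ell)}{\cosh(as)},\qquad N_\ell(h_1,h_2)=\Big(\int(h_1^k-h_2^k)_+\,\omega_\ell\Big)^{1/k}.
\]

\begin{lemma}\label{L1}
Let $\ell(t)\ge2$ be $C^1$ and nonincreasing. Let $h_1$ be a positive subsolution and $h_2$ a positive supersolution of \eqref{eqh} on $\{|s|\le\ell(t),\ t_1\le t\le t_2\}$. Then $N(t)=N_{\ell(t)}(h_1(t),h_2(t))$ satisfies
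\[
N(t_2)\le N(t_1)+C(n)\int_{t_1}^{t_2}e^{-2\ell(t)/5}\,dt .
\]
\end{lemma}

\begin{proof}
We have $\partial_t\omega_\ell\le0$ and $\cL(1/\cosh(as))=-2/\cosh^3(as)<0$. So $(\cL\omega_\ell)_+$ is supported in $\ell-1\le|s|\le\ell$. There it is at most $Ce^{-a\ell/k}\omega_\ell^m$, because $1-m=1/k$. Kato's inequality, the bound $(v_1-v_2)_+\le(v_1^p-v_2^p)_+^m$ and H\"older's inequality give
\[
(N^k)'\le k\int(v_1-v_2)_+\,\cL\omega_\ell\le Ce^{-a\ell/k}N^{k-1}.
\]
Since $a/k=2m\ge2/5$, the lemma follows.
\end{proof}

\begin{prop}\label{inner}
Let $h_i$ be positive solutions of \eqref{eqh} on the cylinder for $-\Lambda_i\le t<\Lambda_i'$, where $\Lambda_i,\Lambda_i'\to\infty$, with $|\nabla\ln h_i|\le C$. Let $z_i$ satisfy \eqref{eqz} and \eqref{zbound} in $\cK_{\Lambda_i}$. Assume that $z_i\to s$ uniformly on bounded sets, and that
\[
\delta_i:=\sup_{|s|\le5\ln\Lambda_i}\big|(h_i-z_i)(\cdot,-\Lambda_i)-\Lambda_i\big|\to0 .
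\]
Then $h_i\to H(s-t)$ in $C^\infty_{\rm loc}$. Moreover $h_i(0,\theta,t)\ge c|t|$ for $-\Lambda_i\le t\le0$ and large $i$, where $c=c(n,C)>0$.
\end{prop}

\begin{proof}
Let $h_i^\pm=|t|+z_i\pm(\delta_i+M|t|^{-1/2})$. If $|t|\ge\Lambda_0(M)$, then $|h_i^\pm-|t||\le(C+2)|t|^{1/4}\le|t|/2$. By \eqref{eqz} and \eqref{zbound}, $\partial_th_i^\pm$ minus the right side of \eqref{eqh} then equals
\[
\pm\frac M2|t|^{-3/2}+\frac{\Delta z_i}{n-2}\Big(\frac1{|t|}-\frac1{h_i^\pm}\Big)-\frac{n-6}{4(n-2)}\frac{|\nabla z_i|^2}{(h_i^\pm)^2}=\Big(\pm\frac M2+O(1)\Big)|t|^{-3/2},
\]
with $O(1)$ independent of $M$. We fix $M$ so large that $h_i^+$ is a supersolution and $h_i^-$ a subsolution. Lemma \ref{L1} with $\ell=5\ln|t|$ gives
\begin{equation}\label{close}
N_\ell(h_i,h_i^+)+N_\ell(h_i^-,h_i)\le C/|t|\qquad\text{for }-\Lambda_i\le t\le-\Lambda_0 .
\end{equation}

Let $\delta>0$. Since $H(y)=y+o(1)$, for large $\Lambda$ and then large $i$ we have
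\[
H(s+\Lambda-\delta)\le h_i^-\le h_i^+\le H(s+\Lambda+\delta)\qquad\text{at }t=-\Lambda,\ |s|\le5\ln\Lambda .
\]
We apply Lemma \ref{L1} again, now with the constant $\ell=5\ln\Lambda$, and get
\[
N_\ell\big(h_i,H(s-t+\delta)\big)+N_\ell\big(H(s-t-\delta),h_i\big)\le C/\Lambda\qquad\text{for }|t|\le\Lambda .
\]
Let $i\to\infty$, $\Lambda\to\infty$ and $\delta\to0$, in this order. Then $h_i^k\to H(s-t)^k$ in $L^1_{\rm loc}$, uniformly for bounded $t$. The gradient bound makes the convergence locally uniform, and interior estimates make it smooth. The lower bound follows from \eqref{close} and the gradient bound when $|t|$ is large, and from the convergence when $|t|$ is bounded.
\end{proof}

\begin{cor}\label{tip}
As $t\to T$,
\begin{equation}\label{conv}
\rho(t)\,h\big(\xi(t)+s,\theta,t+t'/\rho(t)\big)\to H(s-t')\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}
There are $c,C>0$ such that, for each $K\ge1$ and $t$ near $T$,
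\begin{equation}\label{ahead}
h\ge cK/\rho\quad\text{and}\quad|\Rm|\le C\rho/K\qquad\text{on }s\ge\xi+K .
\end{equation}
\end{cor}

\begin{proof}
Along any sequence of times tending to $T$, Proposition \ref{outer} shows that Proposition \ref{inner} applies to the functions in \eqref{conv}, with $\delta_i=0$. This proves \eqref{conv}. It also gives $h(\xi(t_*),\theta,t)\ge c(t_*-t)$ for $t\le t_*$ and $t_*$ near $T$. Any $s\ge\xi(t)+K$ equals $\xi(t_*)$ for some $t_*>t$, and $t_*-t\ge K/2\rho(t)$ because $\xi'\sim\rho$ and $(1/\rho)'\to0$. With \eqref{der} we obtain \eqref{ahead}.
\end{proof}

\section{Construction of supersolutions}\label{sec-super}

It remains to understand the region $s\le\xi$. We put
\[
\beta(t)=(H_0/\rho)^{a/2}e^{-a\xi},
\]
so that $\beta e^{as}$ is the leading term of the soliton near its tip. By \eqref{prof}, $\beta$ is smaller than every power of $T-t$.

\begin{lemma}\label{barrier}
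There is $c_0=c_0(n)\in(0,\frac1{10})$ with the following property. Let $0<\delta\le1$. For $j=1,2$ let $\eta_j(t)>0$ and $s_j(t)$ be continuous and piecewise $C^1$, with $|\eta_j'|+\eta_j|s_j'|\le c_0\delta$. Put $r_1=s-s_1$, $r_2=s_2-s$ and
\[
v_j=\eta_j^{a/2}e^{-ar_j}(1+\delta-\delta e^{-r_j}).
\]
Then $v_2$ is a supersolution of \eqref{eqv} on $s\le s_2$. If in addition $|\ln(\eta_1/\eta_2)|\le c_0(s_2-s_1)$, then $v_1+v_2$ is a supersolution on $s_1\le s\le s_2$.
\end{lemma}

\begin{proof}
For $r_j\ge0$ we have, with dimensional constants,
\[
-\cL v_j\ge c\delta e^{-r_j}v_j,\qquad|\partial_tv_j|\le Cc_0\delta\,v_j/\eta_j,\qquad v_j^{p-1}\le C\eta_je^{-2r_j}.
\]
It is therefore enough to bound each term $(\eta_j/\eta_i)e^{-2r_j}v_i$ by $e^{-r_i}v_i$ or by $2e^{-r_j}v_j$. This is clear if $i=j$. Let $i\ne j$ and $D=r_1+r_2$. If $r_j\ge2D/5$, then $2r_j-r_i\ge D/5$, and the first bound holds. If $r_j\le2D/5$, then $v_i\le2(\eta_i/\eta_j)^{a/2}e^{-aD/5}v_j$. The second bound then holds, since $c_0|1-a/2|\le a/5$.
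\end{proof}

\begin{prop}\label{rough}
There are $t_1<T$ and $C$ such that
\begin{equation}\label{roughb}
v\le C(e^{-as}+\beta e^{as})\qquad\text{for }s\le\xi(t),\ t_1\le t<T .
\end{equation}
Moreover, let $\tilde h\le h$ correspond to a smooth positive solution on $\R^n\times[0,T)$, for instance $\tilde h=h$. If
\begin{equation}\label{crit}
\tilde h(\cdot,t_2)\le\tfrac12(T-t_2)\quad\text{on }s\le\xi(t_2),\qquad\text{for some }t_2\in[t_1,T),
\end{equation}
then $\tilde U\le C\beta$ on $|x|\le e^{\xi}$ for $t$ near $T$.
\end{prop}

\begin{proof}
Let $\eta_2=4H(-K)/\rho$. Fix $K$ large and then $t_1$ near $T$, so that $e^{C_0(T-t_1)}\le2$ and, for $t\ge t_1$,
\[
|\eta_2'|+2\eta_2\xi'\le c_0,\qquad|\rho'/\rho|\le c_0\xi',\qquad h\le\eta_2/2\ \text{ on }s=\xi-K .
\]
Take $\delta=1$, $s_2=\xi-K$, and the constants $s_1=s_2(t_1)$, $\eta_1=\eta_2(t_1)$. Since $R\ge-C_0$, we have $h\le\eta_1$ on $s=s_1$. By Lemma \ref{barrier}, $v\le v_1+v_2$ between $s_1$ and $s_2$. Together with \eqref{cyl} and \eqref{conv} this gives \eqref{roughb}.

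Now assume \eqref{crit}. The function $\eta_2(t)+\big(\frac12(T-t_2)-\frac23(t-t_2)\big)_+$ has derivative at least $-1$, so it is a supersolution of \eqref{eqh}. Since $\tilde h\to0$ as $s\to-\infty$, comparison gives $\tilde h\le\eta_2$ on $s\le\xi-K$ for all $t\ge t_3:=t_2+\frac34(T-t_2)$.

Next use $v_2$ with $s_2=\min\{\xi-K,2\xi-M\}$. For large $M$ we have $\tilde v\le v_2$ on $s\le s_2$ at time $t_3$, because $\tilde U$ is bounded. The same inequality holds on $s=s_2$ for $t\ge t_3$. The function $|x|^{-a}v_2$ has a conical maximum at $x=0$, so its difference with the smooth function $\tilde U$ has no local minimum there. Hence comparison in the ball $|x|\le e^{s_2}$ gives $\tilde v\le v_2$ for $t\ge t_3$. Since $\xi\to\infty$, we have $s_2=\xi-K$ for $t$ near $T$. The range $\xi-K\le s\le\xi$ is covered by \eqref{conv}.
\end{proof}

\begin{prop}\label{casea}
If $h$ satisfies \eqref{crit}, then \eqref{Rrate} and all assertions of Theorem \ref{main} about case {\rm(a)} hold.
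\end{prop}

\begin{proof}
The bound $U\le C\beta$ shows that the solution becomes extinct at $T$. It also shows that the solutions
\[
\bar U(y,t')=\rho^{a/2}e^{a\xi}\,U(e^\xi y,t+t'/\rho)
\]
are locally bounded on $\R^n\times\R$, uniformly as $t\to T$. By \eqref{conv} they converge to the soliton away from $y=0$. Since $R\ge-C_0$, we have $\Delta\bar U\le C\bar U^p/\rho\to0$, and the minimum principle bounds $\bar U$ from below in the unit ball. Interior estimates give smooth convergence on $\R^n$. The statements on curvature follow from this, from \eqref{ahead}, and from the fact that $R$ and $|\Rm|$ of $g_{\rm sol}$ are maximal only at the origin.
\end{proof}

\section{The threshold case}\label{sec-thr}

Let $V=(T-t)^{-a/2}v$, regarded as a function of $\tau$. By \eqref{eqv}, \eqref{prof} and \eqref{roughb},
\begin{gather}
(V^p)_\tau=k(\cL V+V^p),\label{eqV}\\
V\le Ce^{-a(s-\tau/2)}+o(1)\,e^{a(s-\xi)}\qquad\text{for }s\le\xi,\ \text{ as }\tau\to\infty.\label{Vb}
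\end{gather}
By \cite{CGS}, the positive stationary solutions of \eqref{eqV} on the cylinder with $\int V^{p+1}<\infty$ are the round spheres of scalar curvature $1$. They are the functions $\cB_{d,\zeta}$ given by
\begin{equation}\label{bubble}
\cB_{d,\zeta}^{\,p-1}=\frac n{n-2}\,\frac{4\mu^2|x|^2}{(\mu^2+|x-x_1|^2)^2}=\frac n{n-2}\,\frac{1-|\zeta|^2}{(\cosh(s-d)-\zeta\cdot\theta)^2},
\end{equation}
where $\mu>0$, $x_1\in\R^n$, $e^{2d}=\mu^2+|x_1|^2$ and $\zeta=e^{-d}x_1$. Note that $\max\cB_{d,\zeta}>1$.

\begin{prop}\label{caseb}
Suppose that the solution becomes extinct at $T$ and that $h$ does not satisfy \eqref{crit}. Then $g(t)/(T-t)$ converges in $C^\infty_{\rm loc}(\R^n)$ to one of the metrics \eqref{bubble}. For every $\delta>0$ there is $K$ such that $V\le\delta$ on $K\le s\le\xi$ for large $\tau$.
\end{prop}

\begin{proof}
Since $|h_t|\le C$, the function $V$ is bounded. By \eqref{grad}, also $V\le Ce^{as}$.

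\begin{claim}\label{limits}
Let $\tau_i\to\infty$ and $s_i\le\xi$, with $\max_\theta V(s_i,\theta,\tau_i)\ge c>0$. Then a subsequence of $V(s_i+s,\theta,\tau_i+\tau)$ converges in $C^\infty_{\rm loc}$ to some $\cB_{d,\zeta}$. Here $|\zeta|\le\zeta_0<1$, with $\zeta_0$ independent of the sequence.
\end{claim}

\begin{proof}[Proof of Claim \ref{limits}]
Let $\hat V=\chi(s-\tau)V$, $\cG=(-\cL)^{-1}$ and $Z=\hat V-\cG\hat V^p$. By \eqref{der} and \eqref{Vb},
\[
(\hat V^p)_\tau=k\cL Z+\mathsf e,\qquad\|\mathsf e\|_{L^1}\le Ce^{-a\tau/2}.
\]
Put $Q=\int\hat V^p\cG\hat V^p$ and $J=\frac p{p+1}\int\hat V^{p+1}-\frac12Q$. Then $0\le Q\le C\tau$, and
\begin{align*}
J'&=\int Z(\hat V^p)_\tau\le-k\int Z^2+Ce^{-a\tau/2},\\
Q'&=2k\Big(Q-\int\hat V^{p+1}\Big)+o(1)=Q-nJ+o(1).
\end{align*}
By the first line, $J$ has a limit in $[-\infty,\infty)$. If the limit were $-\infty$, or if $Q$ were unbounded, the second line would force $Q$ to grow exponentially. Hence $J$, $Q$ and $\int\hat V^{p+1}$ are bounded, and $\int^\infty\!\int Z^2\,d\tau<\infty$.

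By \eqref{Vb} we have $s_i\le\tau_i/2+C$, so the cut-off disappears in the limit. By \eqref{der} and \eqref{eqV}, the translates of $V^p$ are uniformly Lipschitz in space and time. Any limit satisfies $(V^p)_\tau=k(\cL V+V^p)=0$, because $\cL Z\to0$ in distributions. It is positive by \eqref{der} and has finite volume, so it is some $\cB_{d,\zeta}$, and the convergence is smooth. The bound on $|\nabla\ln V|$ keeps $|\zeta|$ away from $1$.
\end{proof}

Since \eqref{crit} fails, for large $\tau$ there is a largest $s\le\xi$ at which $\max_\theta V^{p-1}\ge1/2$. By Claim \ref{limits} we can choose $d(\tau)$ at bounded distance from this point, and $|\zeta(\tau)|\le\zeta_0$, such that the following hold as $\tau\to\infty$.
\begin{enumerate}[(1)]
\item $V(d(\tau)+s,\theta,\tau+\tau')-\cB_{0,\zeta(\tau)}(s,\theta)\to0$ in $C^\infty_{\rm loc}$.
\item For each $\delta>0$ there is $K$ with $V\le\delta$ on $d+K\le s\le\xi$ for large $\tau$.
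\item $-C\le d\le\tau/2+C$, and $d(\tau+\tau')-d(\tau)\to0$ uniformly for $|\tau'|\le1$.
\end{enumerate}
Indeed, if (2) failed, Claim \ref{limits} would give another sphere further out, on which $V$ exceeds $1$. For the last part of (3), note that by (1) the outermost sphere at either of the two times is still present at the other. So the two spheres lie at bounded distance from each other, and (1) identifies their parameters in the limit.

\begin{claim}\label{nodrift}
The function $d(\tau)$ has a finite limit.
\end{claim}

\begin{proof}[Proof of Claim \ref{nodrift}]
Suppose not. By (3) there is $\varepsilon>0$ for which we can find arbitrarily late intervals $[\tau_0,\tau_1]$ and numbers $\lambda$ with
\[
d(\tau_0)\le\lambda-\varepsilon,\qquad d(\tau_1)\ge\lambda+\varepsilon,\qquad|d-\lambda|\le2\varepsilon\ \text{ on }[\tau_0,\tau_1].
\]
Below, constants do not depend on the interval, and $o(1)$ refers to $\tau_0\to\infty$. For $r=s-\lambda\ge0$ let
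\[
W=V(\lambda-r,\theta,\tau)-V(\lambda+r,\theta,\tau).
\]
By (1) and \eqref{bubble}, for each $K$ and large $\tau_0$ we have $W\ge c_Kr$ on $\{r\le K\}\times[\tau_0,\tau_0+2]$, whereas $W<0$ at $r=1$, $\tau=\tau_1$. We will show that $W$ cannot change sign in this way.

With $\Theta=p\int_0^1(V+\vartheta W)^{p-1}d\vartheta$ we have
\begin{equation}\label{eqW}
(\Theta W)_\tau=k(\cL W+\Theta W).
\end{equation}
On each set $\{r\le K\}\times[\tau_0,\tau_1]$ this reads $W_\tau=\mathsf a\Delta W+\mathsf cW$, where $\mathsf a$, $1/\mathsf a$ and $\mathsf c$ are bounded in $C^1$ in terms of $K$. Fix $\alpha>0$ such that $e^{-\alpha\tau}\sin\pi r$ is a subsolution on $r\le1$. Then use (2) to fix $K\ge1$ such that
\[
pV^{p-1}\le\frac{3k}{4(k+\alpha)}\qquad\text{on }\lambda+K\le s\le\xi .
\]
Let $\bar\tau\in[\tau_0+2,\tau_1)$ be the largest time such that $W\ge0$ on $\{r\le K\}\times[\tau_0,\bar\tau]$. By comparison,
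\begin{equation}\label{Wlow}
W\ge c\,e^{-\alpha(\tau-\tau_0)}\sin\pi r\qquad\text{on }\{r\le1\}\times[\tau_0,\bar\tau].
\end{equation}

Let $W_-=\max\{-W,0\}$ and $X=\int_{r>0}\Theta W_-e^{-ar/2}$. For $\tau\le\bar\tau$, on the set $\{W<0\}$ we have $r>K$ and $\Theta\le pV^{p-1}$. Since $\xi-\lambda\ge\xi/2$, Kato's inequality for \eqref{eqW} gives
\[
X'\le kX-\frac{3k}4\int_{r>0}W_-e^{-ar/2}\le-\alpha X+Ce^{-a\xi/4}.
\]
We have $X(\tau_0)=o(1)$, because $W(\cdot,\tau_0)\ge0$ on any fixed range of $r$ once $\tau_0$ is large. Also $\xi/\tau\to\infty$. Hence $X\le o(1)e^{-\alpha(\tau-\tau_0)}$ on $[\tau_0,\bar\tau]$. Put $\eta=e^{-\alpha(\bar\tau-\tau_0)}$. The local maximum principle for the subsolution $W_-$, which vanishes for $r\le K$, yields
\[
W\ge-o(1)\,\eta\,r\qquad\text{on }\{r\le K+1\}\times[\bar\tau-1,\bar\tau].
\]

On this set let $W_1$ solve the same linear equation, with zero lateral values and initial value $\mathbf 1_{\{r\le1\}}\sin\pi r$. By the strong maximum principle, Hopf's lemma and the compactness of the family of coefficients, $W_1(\cdot,\bar\tau)\ge c\,r$ for $r\le K$. The function $e^{C\tau}r$ is a supersolution. So \eqref{Wlow} and comparison give
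\[
W(\cdot,\bar\tau)\ge c\,\eta\,W_1(\cdot,\bar\tau)-o(1)\,\eta\,r\ge c'\eta\,r\qquad\text{for }r\le K,
\]
with $c'>0$. This contradicts the maximality of $\bar\tau$.
\end{proof}

By (1), Claim \ref{nodrift} and \eqref{grad}, the metrics $g(t)/(T-t)$ are precompact in $C^\infty_{\rm loc}(\R^n)$. All their limits are spheres \eqref{bubble} with the same value of $\mu^2+|x_1|^2$.

Now move the origin to any $x_0\in\R^n$. This preserves \eqref{tail}, since $e^{-s}=o(\e)$. Condition \eqref{crit} still fails, by Proposition \ref{rough}, since $U(x_0,t)\asymp(T-t)^{a/2}$. Hence all limits also have the same value of $\mu^2+|x_1-x_0|^2$, for every $x_0$. This determines $x_1$ and $\mu$, so the limit is unique. The last assertion of the proposition is (2).
\end{proof}

\section{Asymptotic shape of the neck}\label{sec-neck}

In this section $h$ does not satisfy \eqref{crit}. We put $\kappa=T-t$ if the solution becomes extinct at $T$, and $\kappa=1$ otherwise. Let
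\[
\xi_1=\tfrac12\ln\big(\kappa/(T-t)\big),
\]
which equals $0$ or $\tau/2$ respectively. The neck will be the region between $\xi_1$ and $\xi$.

\begin{lemma}\label{left}
As $t\to T$, $V(\xi_1+s,\theta,\tau)$ converges locally uniformly to a function $V_\infty$, and $V_\infty\sim b_0e^{-as}$ as $s\to\infty$ for some $b_0>0$. For each $\delta>0$ there is $K$ with $V\le\delta$ on $\xi_1+K\le s\le\xi$ for $t$ near $T$. For each $K$ we have $|\Rm|\le C_K/(T-t)$ on $|x|\le e^{\xi_1+K}$.
\end{lemma}

\begin{proof}
If $\kappa=T-t$, this follows from Proposition \ref{caseb}. Let $\kappa=1$, so that $U$ is smooth and positive on $\R^n\times[0,T]$. The second assertion follows from \eqref{Vb}, and the third from \eqref{grad} and \eqref{der}.

For the first, consider the Kelvin transform $f(y,t)=e^{as}v$, where $y=e^{-s}\theta$. It solves the Euclidean equation in \eqref{eqv}. By \eqref{grad} and \eqref{roughb},
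\[
f\asymp1,\qquad|\nabla f|\le C/|y|,\qquad\Delta f\le C\qquad\text{for }e^{-\xi/3}\le|y|\le1 .
\]
At $t=T$ these bounds hold on the whole punctured ball. The spherical mean $\bar f(r)$ of $f(\cdot,T)$ therefore satisfies $\bar f'\le Cr$, so it has a limit $b_0>0$ as $r\to0$.

Since $\tau=o(\xi)$, the solutions $f(ry,T+r^2t)$ subconverge as $r\to0$, locally uniformly on $(\R^n\setminus\{0\})\times(-\infty,0]$. Any limit $f_\infty$ satisfies $f_\infty\asymp1$ and $|\nabla f_\infty|\le C/|y|$. As $n\ge3$, it is a weak solution with locally square integrable gradient across $y=0$. Thus $f_\infty^p$ is a bounded ancient solution of a uniformly parabolic equation in divergence form. By the Nash--Moser H\"older estimate it is constant, and $f_\infty(\cdot,0)$ has spherical means $b_0$. So $f_\infty\equiv b_0$. Taking $r=\sqrt{T-t}$ we obtain $V_\infty=b_0e^{-as}$.
\end{proof}

Put $b=b_0\kappa^{a/2}$, $\hat v_1=be^{-as}$, $\hat v_2=\beta e^{as}$ and $\hat v=\hat v_1+\hat v_2$.

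\begin{prop}\label{neck}
As $s-\xi_1\to\infty$ and $\xi-s\to\infty$, the function $v/\hat v-1$ tends to zero together with all its spatial derivatives. In particular $Rh=-\cL v/v\to0$.
\end{prop}

\begin{proof}
By \eqref{der} and interpolation it suffices to prove $v/\hat v\to1$. Let $0<\delta<1/2$. We take $K$ large in terms of $\delta$, and then $t_2$ near $T$.

\emph{Upper bound.} Define $\eta_1,\eta_2$ by
\[
\eta_1^{a/2}=(1+\delta)be^{-a(\xi_1+K)},\qquad\eta_2^{a/2}=(1+\delta)\beta e^{a(\xi-K)} .
\]
They are constant multiples of $T-t$ and of $1/\rho$, with constants $O(e^{-2K})$. For $t\ge t_2$, Lemma \ref{left} gives $h\le\eta_1$ on $\xi_1+K\le s\le\xi$. Likewise \eqref{conv} and \eqref{roughb} give $h\le\eta_2$ on $\xi/4\le s\le\xi-K$. With $\tau_2=-\ln(T-t_2)$ let
\[
s_1=\max\{\xi_1+K,\ \tfrac18\xi(t_2)-(\tau-\tau_2)\},\qquad s_2=\min\{\xi-K,\ 2\xi-\tfrac74\xi(t_2)\}.
\]
Then $s_1\le\xi/8$, $s_2\ge\xi/4$, $|s_1'|\le1/(T-t)$ and $|s_2'|\le3\rho$. Also $\ln(\eta_1/\eta_2)=o(\xi)$, so Lemma \ref{barrier} applies.

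We have $v\le v_1+v_2$ on $s=s_1$ and on $s=s_2$. At $t=t_2$ the domain is $\xi/8\le s\le\xi/4$, where $v\le Ce^{-as}\le v_1$ by \eqref{roughb}. Hence $v\le v_1+v_2$ for all $t\ge t_2$. For $t$ near $T$ we have $s_1=\xi_1+K$ and $s_2=\xi-K$, and so $v\le(1+\delta)^2\hat v$ between these points.

\emph{Lower bound.} Fix $t$ near $T$. With $r_1=s-\xi_1-K$ and $r_2=\xi-K-s$ put
\[
v^-=(1-\delta)^2\sum_{j=1}^2\hat v_j\,(1+\delta e^{-r_j}).
\]
By Lemma \ref{left} and \eqref{conv}, $v^-\le(1-\delta)\hat v\le v$ where $r_1=0$ or $r_2=0$. In between we have $\hat v_j^{p-1}\le Ce^{-2K-2r_j}$, and therefore
\[
\cL v^-\ge c\delta\sum_je^{-r_j}\hat v_j\ge C_0(v^-)^p .
\]
On the other hand $\cL v=-Rv^p\le C_0v^p$. So $v^--v$ has no positive interior maximum, and $v\ge(1-\delta)^2\hat v$.
\end{proof}

We may write $\hat v=h_N^{a/2}\cosh a(s-s_N)$, where
\begin{equation}\label{hN}
h_N=(4b\beta)^{1/a}={\rm const}\cdot\Big(\frac\kappa\rho\Big)^{1/2}e^{-\xi},\qquad s_N=\frac\xi2+\frac14\ln(\kappa\rho)+{\rm const}.
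\end{equation}

\begin{prop}\label{curv}
As $t\to T$, $h_N\sup|\Rm|$ tends to a positive constant, and $g/h_N$, based at points of maximal $|\Rm|$, converges to $(n-1)(n-2)g_{\rm Sch}$. Moreover $\sup R\sim2\rho$.
\end{prop}

\begin{proof}
By Proposition \ref{neck}, $h(s_N+s,\theta,t)/h_N\to\cosh^{2/a}(as)$ in $C^\infty_{\rm loc}$. The curvature norm of $g_{\rm Sch}$ is a positive multiple of $\cosh^{-n/a}(as)$. On $\xi_1+K\le s\le\xi-K$, \eqref{der} gives $h_N|\Rm|\le Ce^{-2|s-s_N|}$. Elsewhere $|\Rm|\le C\rho=o(1/h_N)$, by Lemma \ref{left} and Corollary \ref{tip}. This proves the first sentence.

Since $H'/H\to2$ at $-\infty$, \eqref{conv} gives $\sup R\ge(2-o(1))\rho$. For the upper bound let $\delta>0$ be small and $K$ large. Put
\[
s_2=\xi-K,\qquad s_1=2s_N-s_2,\qquad r_1=s-s_1,\quad r_2=s_2-s,\quad r=\min\{r_1,r_2\}.
\]
On $s\ge s_2$ we have $R\le(2+o(1))\rho$ by Corollary \ref{tip}. By \eqref{hN} and \eqref{prof}, $s_1-\xi_1\to\infty$. On $s\le s_1$ we have $R=o(\rho)$. This follows from Lemma \ref{left} where $s-\xi_1$ is bounded above, and from $Rh\to0$ and $\rho h\ge c_K$ where $s-\xi_1\to\infty$.

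In the remaining region $s_1\le s\le s_2$, Proposition \ref{neck} gives
\[
|v/\hat v-1|\le\delta,\qquad|Rh|\le\delta,\qquad\rho h\le Ce^{-2K-2r}.
\]
Differentiating $\cL v=-hRv$ in time, we get $(p-1)h\big((Rv)_t-R^2v\big)=\cL(Rv)$. Let $\Gamma=\hat v_1\psi(r_1)+\hat v_2\psi(r_2)$, where $\psi\ge1$ and $|\psi'|\le\psi$, so that $|\Gamma_t|\le C\rho\Gamma$. At a positive interior spatial maximum of $Y=Rv/(\rho\Gamma)$ we have
\begin{equation}\label{Y}
\frac{Y_t}Y\le\frac1h\Big(Rh+C\rho h+\frac{\cL\Gamma}{(p-1)\Gamma}\Big).
\end{equation}
On the boundary of the region $Y\le2(1+\delta)+o(1)$. Suppose that the right side of \eqref{Y} is at most $-\rho$. Since $\int^T\rho\,dt=\infty$, it then follows that $\limsup_{t\to T}\max Y\le2(1+\delta)$.

We use this twice. First take $\psi(r)=e^{r/2}$. Then $\cL\Gamma=-c(n)\Gamma$, so the supposition holds. As $\Gamma\le2e^{r/2}\hat v$, we get $R\le C\rho e^{r/2}$, and hence $Rh\le Ce^{-2K-3r/2}$ for $t$ near $T$. Next take $\psi(r)=1+\delta-\delta e^{-r}$. Then $\cL\Gamma\le-c\delta e^{-r}\Gamma$, so the supposition holds again if $K$ is large. We obtain $R\le(2+C\delta)\rho$ for $t$ near $T$, and $\delta$ is arbitrary.
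\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
The convergence on $\R^n\setminus\{0\}$ is \eqref{conv}. If $h$ satisfies \eqref{crit}, Proposition \ref{casea} gives (a) and \eqref{Rrate}. Otherwise Propositions \ref{caseb} and \ref{curv}, with \eqref{hN}, give \eqref{Rrate} and either (b) or (c), together with the Schwarzschild limit. The cases exclude one another, since $U(0,t)$ is comparable to $\beta$, $(T-t)^{a/2}$ and $1$ respectively. The singularity is of type II because $(T-t)\rho\to\infty$.

Under \eqref{below} we have $h\le T-t$ by \eqref{cyl}. This excludes (c). It also excludes (b), since $V\le1<\max\cB_{d,\zeta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $\phi=(s/A)^{-1/\gamma}$, $0<\eta<1$, and $\varphi'(s)=(\ln s)^{-1/2}$. Choose a smooth radial datum with $h(\cdot,0)<T$ and
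\[
h(s,0)=T-\phi(s)+\eta\,\e(s)\sqrt{\ln s}\,\sin\varphi(s)\qquad\text{for large }s .
\]
Proposition \ref{harnack} uses only that the end is cylindrical, and it applies with $t_0=0$. Take $y_i\to\infty$ with $\varphi(y_i)\in\pi+2\pi\mathbb Z$. Put $t_i=T-\phi(y_i)$ and $\omega_i=(\ln y_i)^{-1/2}$. By Taylor's theorem, for any fixed $C$,
\[
\rho(t_i)\big(h(y_i+s,0)-t_i\big)=s-\eta\,\omega_i^{-1}\sin(\omega_is)+o(1)\qquad\text{uniformly for }|s|\le C\ln y_i .
\]
Let $\vartheta=1-\eta\exp\big(-\frac{1+1/\gamma}{n-2}\big)$, $\rho_i=\rho(t_i)/\vartheta$ and $\Lambda_i=t_i\rho_i$. Define
\[
h_i=\rho_i\,h\Big(y_i+s,\,t_i+\frac t{\rho_i}\Big),\qquad z_i=\frac1\vartheta\Big(s-\eta\Big(\frac{|t|}{\Lambda_i}\Big)^{\omega_i^2/(n-2)}\frac{\sin(\omega_is)}{\omega_i}\Big).
\]
The $z_i$ satisfy \eqref{eqz} and \eqref{zbound}, and $z_i\to s$ because $\omega_i^2\ln\Lambda_i\to1+1/\gamma$. By Proposition \ref{inner}, $h_i\to H(s-t)$. Hence
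\[
\liminf_{i\to\infty}\,(T-t_i)^{1+\gamma}\sup|\Rm|(\cdot,t_i)\ge\frac1\vartheta\,\frac{2\gamma A}{\sqrt{n(n-1)}} .
\]
Since $\vartheta<1$, \eqref{powerrate} fails.

(ii) The solutions $u^\lambda$ increase with $\lambda$. They depend continuously on $\lambda$ in $L^1_{\rm loc}$ by the contraction principle, and hence locally uniformly for $t<T$. So the set of $\lambda\ge0$ in case (c) is open. It contains all large $\lambda$. Indeed, a round sphere with extinction time $2T$, sufficiently concentrated at a point where $\psi>0$, lies below $u_0+\lambda\psi$ for large $\lambda$.

The set of $\lambda$ in case (a) is also open in $[0,\infty)$. Let $\lambda_0$ belong to it, and take $\xi$ and $t_1$ in Proposition \ref{rough} to be those of $u^{\lambda_0+1}$. By (a) and \eqref{roughb}, $h^{\lambda_0}$ satisfies \eqref{crit} strictly at some late time. So $h^\lambda$ satisfies \eqref{crit} for $\lambda$ near $\lambda_0$. Then $U^\lambda(0,t)\le C\beta$, which excludes (b) and (c).

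By connectedness, it remains to show that at most one $\lambda$ is in case (b). Suppose that two are, with normalized solutions $V<\tilde V$. Their limits are ordered spheres of equal volume, so both equal the same $\cB$. We have $V\ge(1-o(1))\cB$ uniformly on the cylinder. This follows from Proposition \ref{caseb} for $s\le K$, from Proposition \ref{neck} for $K\le s\le\xi-K$, and from Corollary \ref{tip} for $s\ge\xi-K$, where $\cB\le C_Ke^{-a\xi}$.

Let $X=\int(\tilde V^p-V^p)\cB>0$. Using \eqref{eqV}, $\cL\cB=-\cB^p$ and $\tilde V^p-V^p\ge pV^{p-1}(\tilde V-V)$, we find
\[
X'=kX-k\int(\tilde V-V)\cB^p\ge k\Big(1-\frac{1+o(1)}p\Big)X=(1-o(1))X .
\]
So $X\to\infty$. This is impossible, since $V$ and $\tilde V$ are bounded and $\cB$ is integrable.
\end{proof}

\begin{thebibliography}{DdPS}

\bibitem[B1]{B1} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005), 217--278.

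\bibitem[B2]{B2} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007), 541--576.

\bibitem[CGS]{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem[CD]{CD} B. Choi and P. Daskalopoulos, \emph{Yamabe flow: steady solitons and type II singularities}, Nonlinear Anal. 173 (2018); arXiv:1709.03192.

\bibitem[CDK]{CDK} B. Choi, P. Daskalopoulos and J. King, \emph{Type II singularities on complete non-compact Yamabe flow}, J. Reine Angew. Math. 772 (2021); arXiv:1809.05281.

\bibitem[Ch]{Ch} B. Chow, \emph{The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature}, Comm. Pure Appl. Math. 45 (1992), 1003--1014.

\bibitem[DdPS]{DdPS} P. Daskalopoulos, M. del Pino and N. Sesum, \emph{Type II ancient compact solutions to the Yamabe flow}, J. Reine Angew. Math. 738 (2018), 1--71.

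\bibitem[DK]{DK} P. Daskalopoulos and C. Kenig, \emph{Degenerate diffusions}, EMS Tracts in Mathematics 1, 2007.

\bibitem[DKS]{DKS} P. Daskalopoulos, J. King and N. Sesum, \emph{Extinction profile of complete non-compact solutions to the Yamabe flow}, Comm. Anal. Geom. 27 (2019); arXiv:1306.0859.

\bibitem[DS1]{DS1} P. Daskalopoulos and N. Sesum, \emph{On the extinction profile of solutions to fast diffusion}, J. Reine Angew. Math. 622 (2008), 95--119.

\bibitem[DS2]{DS2} P. Daskalopoulos and N. Sesum, \emph{The classification of locally conformally flat Yamabe solitons}, Adv. Math. 240 (2013), 346--369.

\bibitem[dPS]{dPS} M. del Pino and M. S\'aez, \emph{On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$}, Indiana Univ. Math. J. 50 (2001), 611--628.

\bibitem[HR]{HR} F. Hamel and L. Roques, \emph{Fast propagation for KPP equations with slowly decaying initial conditions}, J. Differential Equations 249 (2010); arXiv:0906.3164.

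\bibitem[HP]{HP} M. A. Herrero and M. Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

\bibitem[HePo]{HePo} P. Hess and P. Pol\'a\v cik, \emph{Symmetry and convergence properties for non-negative solutions of nonautonomous reaction-diffusion problems}, Proc. Roy. Soc. Edinburgh Sect. A 124 (1994).

\bibitem[HK]{HK} K. M. Hui and S. Kim, \emph{Vanishing time behavior of solutions to the fast diffusion equation}, arXiv:1811.04410.

\bibitem[M]{M} S. Maeta, \emph{Complete gradient Yamabe solitons}, arXiv:2610.21078.

\bibitem[SS]{SS} H. Schwetlick and M. Struwe, \emph{Convergence of the Yamabe flow for ``large'' energies}, J. Reine Angew. Math. 562 (2003), 59--100.

\bibitem[X]{X} J. Xiong, \emph{A dual Yamabe flow and related integral flows}, arXiv:2312.15852.

\bibitem[Y]{Y} R. Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994), 35--50.

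\end{thebibliography}

\end{document}
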